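# Time-limited imaging of planar media with impedance of bounded variation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Real acoustic media are discontinuous, and their echoes are recorded for a finite time. In more than one dimension, existing uniqueness theorems for such data need the discontinuities to be isolated or to have a favourable sign. We remove these restrictions on the impedance in two dimensions. Suppose that the impedance has bounded variation and the wave speed is a bounded measurable function of depth. Then boundary measurements over a finite time determine both coefficients among all bounded measurable media. Surface reflection data alone determine the impedance in a laterally periodic half plane. The required time is a constant times the size of the medium plus the total variation of the impedance. The jumps may be large, of either sign, and dense. In place of Carleman estimates, the proof uses two-sided exponential bounds for a Fredholm determinant, which allow static solutions to be continued holomorphically to high frequency.

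## 1 Introduction

Gibson [Gi] singles out the combination of discontinuous coefficients and finite recording time as the main theoretical difficulty in acoustic imaging. For finitely many flat layers he describes exactly how the data depend on the medium. Sedimentary rock, however, is also faulted, folded and filled with inclusions at many scales. The forward problem makes sense for all bounded measurable coefficients [BSS]. The question for imaging is whether time-limited data still determine a medium whose discontinuities have no particular geometry.

This paper answers the question in the plane for impedances of bounded variation (BV), when the wave speed is layered. The results are as follows.

I. Boundary data over a finite time determine such a medium among all bounded measurable media.

II. In a laterally periodic half plane, time-limited reflection data determine the impedance, even if the layered speed is unknown.

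III. No wave in such a medium can remain confined to a bounded region for longer than a definite time.

IV. Up to a scalar factor, every static solution of exponential growth extends to a holomorphic family of solutions of size $e^{CN}$, for frequencies of order $N$.

Item IV implies the other three.

### 1.1 Related literature

In one dimension, Krein's theory of strings requires no regularity of the coefficients [DM]. In higher dimensions the standard approach is Belishev's boundary control method [Be], which rests on the unique continuation theorems of Robbiano and Tataru [Ro], [Ta]. See [BK] for our equation with unit speed and smooth impedance, and [FK] for nonsmooth lower order terms.

Piecewise smooth media are treated in [KK], [CHKU] and [Fi]. These works allow any dimension and laterally varying speeds, but they rely on smoothness between the interfaces. Ervedoza, Imba, Mercado and Osses [EIMO] prove observability for measurable coefficients under a multiplier condition, which prescribes the signs of the jumps. We know of no earlier finite-time uniqueness theorem, for waves or for coefficients, that covers general BV impedances in more than one dimension, even at constant speed.

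For static data, Astala and Päivärinta [AP] proved uniqueness for all bounded measurable planar conductivities, and we use their theorem. In dimension three and higher, static uniqueness fails already in $W^{1,1}$ [CJLT].

Several of our tools are borrowed:

- Exponentially growing Green's functions go back to Faddeev [Fa], and determinant bounds for counting poles to Melrose [Me].
- We apply the similarity principle of Bers and Vekua to the first order system of [BU]. Compare its quantitative use in [KSW].
- Static solutions serve as control targets in [PBK].
- The last step of §4.5 is a compactness argument of the type in [BLR].
- Section 4.6 uses Blagoveshchenskii's identity and continuation of data in time [Be], [KL], followed by a two-frequency argument in the spirit of [Na].

The new ingredients are the determinant bounds of §§4.2–4.3 and their use to pass from finite time to zero frequency.

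## 2 The model

Write $x=(y,z)$, with $z$ denoting depth, and fix $\Lambda\ge1$. A *medium* is a pair $(\eta,\rho)$ of measurable functions with values in $[\Lambda^{-1},\Lambda]$. Waves satisfy
$$\rho\eta\,u_{tt}=\operatorname{div}(\eta\nabla u).\tag{2.1}$$
The wave speed is $\rho^{-1/2}$. We call $\eta$ the impedance, since for $\rho=1$ and $\eta=\eta(z)$ vertically travelling waves obey the model of [Gi]. Set
$$P_s=-\operatorname{div}\eta\nabla+s\rho\eta\qquad(s\in\mathbb C).$$
Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, $\mathcal C=\mathbb T\times\mathbb R$ and $\mathcal C_+=\mathbb T\times(0,\infty)$.

### 2.1 Time-limited data

Let $\Omega$ be a bounded Lipschitz domain in the plane, or let $\Omega=\mathcal C_+$. Let $L=-(\rho\eta)^{-1}\operatorname{div}\eta\nabla$ be the Neumann operator in $L^2(\Omega,\rho\eta\,dx)$. A boundary flux $g\in H^{-1/2}(\partial\Omega)$ acts on $H^1(\Omega)$ through the trace. The impulsive flux $g\,\delta(t)$ generates the wave
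$$W(t)g=L^{-1/2}\sin(t\sqrt L)\,g .$$
Its primitive in time lies in $H^1(\Omega)$, so we can define
$$R(t)g=L^{-1}\bigl(1-\cos t\sqrt L\bigr)g\,\big|_{\partial\Omega},\qquad \|R(t)\|_{H^{-1/2}\to H^{1/2}}=O(1+t^2).$$
The impulse response at the boundary is $R'$. By *data up to time $T$* we mean the restriction of $R$ to $[0,T]$.

For $\mu>0$, the Neumann-to-Dirichlet map of $P_{\mu^2}$ is $\mathcal N(\mu)=\mu\int_0^\infty e^{-\mu t}R(t)\,dt$. Hence two media with the same data up to time $T$ satisfy
$$\|\mathcal N_1(\mu)-\mathcal N_2(\mu)\|=O(e^{-\mu T})\qquad(\mu\ge1).\tag{2.2}$$

### 2.2 Media of bounded variation

Let $h>0$ and $V\ge0$. Define $\mathcal F(h,V)$ to be the set of media on $\mathcal C$ such that

1. $\rho$ depends only on $z$;
2. $\eta=\rho=1$ outside the slab $Q=\mathbb T\times[0,h]$;
3. the total variation $|D\eta|(\mathcal C)$ is at most $V$.

For example, $\eta$ may jump across a dense family of circles with summable radii. Such an impedance is discontinuous in every open subset of the slab.

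Throughout, $C$ and $c$ denote positive constants depending only on $\Lambda$. Constants $C'$ may depend also on $h,V,T$ and on any fixed solutions under discussion. They never depend on the large parameter $N$, on Fourier indices, or on the smoothness of $\eta$.

### 2.3 The essential question

Estimate (2.2) concerns large $\mu$, whereas [AP] requires exact equality at $\mu=0$. One cannot simply continue $\mathcal N(\mu)$ through a large disc, because it has singularities there. We therefore ask whether individual solutions of $P_su=0$ can be chosen holomorphic on a disc $|s|<cN^2$, with norm at most $e^{CN}$. The exponent must be linear in $N$, since (2.2) offers a gain of only $e^{-cTN}$.

## 3 Statement of the main results

### 3.1 Key ingredient: continuation of static solutions

Let $(\eta,\rho)\in\mathcal F(h,V)$. A *static solution of degree $k$* is a solution $w\in H^1_{\rm loc}(\mathcal C)$ of $P_0w=0$ with $w=O(e^{k|z|})$ as $|z|\to\infty$, where $k$ is a nonnegative integer. Writing $w=\sum w_n(z)e^{iny}$, put
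$$b_n(w)=\bigl(w_n(h),\,w_n'(h+)\bigr).$$
For $|n|>k$ we have $w_n'=-|n|w_n$ below the slab. Thus $|b_n(w)|\le C'(1+|n|)$.

For $b\in\mathbb C^2$ let $p_n(s,b)=e^{iny}\psi(z)$, where $\psi''=(n^2+s\rho)\psi$ and $(\psi(h),\psi'(h))=b$. Let
$$D_N=\{s\in\mathbb C:\ |s|<N^2/(40\Lambda)\}.$$

**Theorem 3.1.** *Let $N\ge8$ be a power of two. There exist a holomorphic function $d$ on $D_N$ and, for $|n|<N$, solutions $u_n(s,b)\in H^1_{\rm loc}(\mathcal C)$ of $P_su=0$, holomorphic in $s\in D_N$ and linear in $b$, such that:*

*(a) $\|u_n(s,b)\|_{H^1(\mathbb T\times(-h,2h))}\le C'e^{C(h+V)N}|b|$ and $|d(0)|\ge e^{-CVN}/C'$;*

*(b) $u_n(s,b)-d(s)p_n(s,b)\in H^1(\mathcal C_+)$;*

*(c) every static solution $w$ of degree less than $N$ satisfies*
$$d(0)\,w=\sum_{|n|<N}u_n\bigl(0,b_n(w)\bigr).$$

### 3.2 Unique continuation in finite time

In the next three theorems $C_0$ depends only on $\Lambda$.

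**Theorem 3.2.** *Let $(\eta,\rho)\in\mathcal F(h,V)$ and $T\ge C_0(h+V)$. A finite energy solution of (2.1) on $\mathcal C$ that is supported in $Q$ for all $|t|\le T$ is identically zero.*

### 3.3 How the data determine the medium

**Theorem 3.3.** *Let $\Omega\subset\mathbb R^2$ be a bounded simply connected Lipschitz domain. Let $(\eta_1,\rho_1)$ be a medium on $\Omega$ with $\eta_1\in BV(\Omega)$ and $\rho_1=\rho_1(z)$. Let $V$ be the total variation of $\eta_1$, extended by $1$ to the plane. Let $(\eta_2,\rho_2)$ be an arbitrary medium on $\Omega$. If the two media have the same data up to a time*
$$T\ge C_0(\operatorname{diam}\Omega+V),$$
*then $\eta_1=\eta_2$ and $\rho_1=\rho_2$ almost everywhere.*

The second medium is merely measurable, and its speed need not be layered. In the final theorem, sources and receivers lie only on the surface $z=0$.

**Theorem 3.4.** *Let $(\eta_1,\rho_1),(\eta_2,\rho_2)\in\mathcal F(h,V)$. If their restrictions to $\mathcal C_+$ have the same data up to a time $T\ge C_0(h+V)$, then $\eta_1=\eta_2$ almost everywhere.*

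## 4 Proof of the main results

In §§4.1–4.3 we assume that $\eta$ is smooth, that it equals $1$ outside $\mathbb T\times(-h,2h)$, and that $\int|\nabla\eta|\le V$. Sufficiently fine mollifications of the impedances in $\mathcal F(h,V)$ have these properties. The function $\rho$ is never mollified.

### 4.1 Two Green's functions

Let $\Gamma_M=(-\operatorname{div}\eta\nabla+M^2\eta)^{-1}$ on $\mathcal C$, with kernel $\Gamma_M(x,x')$.

**Lemma 4.1.** *There is $A=A(\Lambda)\ge4$ with the following property. If $N\ge1$, $M=AN$, and $E(x)=e^{2N|z-z'|}\Gamma_M(x,x')$, then*
$$N^2\|E\|_{L^1}+N\|E\|_{L^2}+N^{1/2}\bigl\||D_y|^{1/2}E\bigr\|_{L^2}\le C .$$

*Proof.* We have $\Gamma_M(\cdot,x')=\int_0^\infty e^{-M^2t}q_t\,dt$, where $q_t$ is the heat kernel of $L_0=-\eta^{-1}\operatorname{div}\eta\nabla$ with pole $x'$. Put $m=e^{2N|z-z'|}$. We use the Gaussian bound [SC]
$$0\le q_t\le C(t^{-1}+t^{-1/2})\,e^{-c\operatorname{dist}(x,x')^2/t}$$
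and the Davies–Gaffney estimate
$$\|m\nabla e^{-tL_0}f\|_2\le Ct^{-1/2}e^{CN^2t}\|mf\|_2 .$$
The latter holds because the form of $mL_0m^{-1}+CN^2$ is uniformly sectorial and controls the gradient. Since $q_t=e^{-tL_0/2}q_{t/2}$, these give
$$\|mq_t\|_1+t^{1/2}\|mq_t\|_2+t\|m\nabla q_t\|_2\le Ce^{CN^2t}.$$
By interpolation, $\||D_y|^{1/2}mq_t\|_2\le Ct^{-3/4}e^{CN^2t}$. Choose $A^2\ge2C$ and integrate in $t$. ∎

Next we construct a right inverse $G(s)$ of $-\Delta+s\rho$ for $s\in D_N$, one Fourier mode at a time.

For $a\ge N/2$ we have $|s|\Lambda\le a^2/10$. Hence the equation
$$\ell(z)=\int_z^\infty e^{-2a(z'-z)}\bigl(s\rho-\ell^2\bigr)(z')\,dz'$$
is solved by contraction in the ball $\|\ell\|_\infty\le a/10$, holomorphically in $s$. The function $\lambda_a=a+\ell$ satisfies $\lambda_a^2-\lambda_a'=a^2+s\rho$, so
$$-\partial_z^2+a^2+s\rho=(\lambda_a-\partial_z)(\partial_z+\lambda_a).\tag{4.1}$$
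Differentiating the Riccati equation in $a$ gives $\|\partial_a\ell\|_\infty\le\frac1{10}(1+\|\partial_a\ell\|_\infty)$. Therefore $|\partial_a\lambda_a-1|\le1/9$.

Define the weight
$$\varphi(z)=\int_0^z\operatorname{Re}\lambda_{N-1/2},\qquad 0.8N\le\varphi'\le1.1N .$$
It depends on $s$, and equals $(N-\frac12)z$ at $s=0$. The action $G_n$ of $G(s)$ on the $n$th mode is as follows.

*Modes $|n|<N/2$.* Let $G_n$ be the Volterra inverse that integrates from $z=+\infty$. Since $|n^2+s\rho|\le(0.55N)^2$, the kernels of $NG_n$ and $\partial_zG_n$ are bounded by $Ce^{0.55N(z'-z)}$. They are supported in $z'>z$.

*Modes $a=|n|\ge N/2$.* Put $\gamma_n=\lambda_a-\varphi'$ and $\alpha_n=|a-N+\frac12|$. Then $\operatorname{Re}\gamma_n$ has constant sign, and
$$\tfrac89\alpha_n\le|\operatorname{Re}\gamma_n|\le\tfrac{10}9\alpha_n .$$
Let $\mathcal V_n$ be the bounded inverse of $\partial_z+\gamma_n$. It integrates from $-\infty$ if $a\ge N$ and from $+\infty$ otherwise. Let $\mathcal W_n$ have kernel $\exp(-\int_z^{z'}(\lambda_a+\varphi'))$ on $z'>z$. In accordance with (4.1), set
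$$e^\varphi G_ne^{-\varphi}=\mathcal V_n\mathcal W_n,\qquad\text{so that}\qquad e^\varphi\partial_zG_ne^{-\varphi}=\mathcal W_n-\lambda_a\mathcal V_n\mathcal W_n .$$

The kernels of the $G_n$ are holomorphic in $s$, and $e^\varphi G(s)e^{-\varphi}$ is uniformly bounded on $L^2$.

Call a family of kernels $k_n$ *short* if $|k_n(z,z')|\le Ce^{-c(N+|n|)|z-z'|}$. The formulas above show that each component of $e^\varphi\nabla G(s)e^{-\varphi}$ acts on the $n$th mode as
$$k_n+m_n\mathcal V_n\mathcal W_n .\tag{4.2}$$
Here $k_n$ is short, $|m_n(z)|\le CN$, and $m_n=0$ unless $N/2\le|n|\le2N$. Indeed, for $|n|>2N$ we have $\alpha_n\ge|n|/2$, so that $n\mathcal V_n\mathcal W_n$ is itself short.

### 4.2 An upper bound for the determinant

Let $G$ be a right inverse of $-\Delta+q(z)$, and put $\kappa=M^2-q$. Define
$$S(G,M)=\Gamma_M+G\kappa\Gamma_M,\qquad K(G,M)=\nabla\eta\cdot\nabla G\kappa\Gamma_M .$$
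The operator $-\operatorname{div}\eta\nabla+q\eta$ sends $\Gamma_M\sigma$ to $\sigma-\kappa\eta\Gamma_M\sigma$. It sends $G\kappa\Gamma_M\sigma$ to $\kappa\eta\Gamma_M\sigma-K\sigma$. Hence
$$(-\operatorname{div}\eta\nabla+q\eta)\,S(G,M)=I-K(G,M).\tag{4.3}$$

Let $\nu=|\nabla\eta|\,dx$. We regard $K$ as an operator on the Hilbert space $X$ of functions $\sigma=e^{-\varphi}f|\nabla\eta|$, with norm $\|\sigma\|_X=\|f\|_{L^2(\nu)}$. Different weights give equivalent norms, and therefore the same determinant. Note that $\|e^\varphi\sigma\|_1\le\sqrt V\|\sigma\|_X$. Write $J_M=(-\Delta+M^2)^{-1}$.

**Proposition 4.2.** *For $N\ge8$, $M=AN$ and $s\in D_N$, the operator $K(G(s),M)$ has trace norm at most $CVN$. The same holds for $K(J_{2M},M)$, with weight $\varphi=0$.*

*Proof.* Suppose that a kernel on $L^2(\nu)$ has the form $\langle\mathbf a(x),\mathbf b(x')\rangle$, with $\mathbf a,\mathbf b$ taking values in a Hilbert space. It is then a product of two Hilbert–Schmidt operators, and its trace norm is at most $V\sup\|\mathbf a\|\sup\|\mathbf b\|$. Call $\sup\|\mathbf a\|\sup\|\mathbf b\|$ its *cost*. We split the kernel of $K$ into pieces of total cost $CN$.

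For fixed $x'$ put
$$F(x)=e^{\varphi(z)-\varphi(z')}\kappa(z)\Gamma_M(x,x')=\sum_n F_n(z)e^{iny}.$$
Since $|\kappa|\le CN^2$, Lemma 4.1 gives
$$\|F_n\|_1\le C,\qquad \sum_n(N+|n|)\|F_n\|_2^2\le CN^3.\tag{4.4}$$
The kernel of $K$ is $(e^\varphi\nabla Ge^{-\varphi}F)(x)$ dotted with the unit vector $\nabla\eta/|\nabla\eta|$. It therefore suffices to treat the two parts of (4.2).

For the short part, use the vectors in $\bigoplus_nL^2(\mathbb R)$ given by
$$\mathbf a(x)=\bigl((N+|n|)^{-1/2}e^{iny}k_n(z,\cdot)\bigr)_n,\qquad \mathbf b(x')=\bigl((N+|n|)^{1/2}F_n\bigr)_n .$$
Then $\|\mathbf a\|^2\le C\sum(N+|n|)^{-2}\le C/N$. By (4.4), the cost is at most $CN$. This also proves the assertion about $J_{2M}$, whose gradient is short.

For the other part, fix $n$ and let $f=N\mathcal W_nF_n$. Then $\|f\|_1\le C$ and $\|f\|_\infty\le CN$, so $\|f\|_2^2\le CN$. Suppose that $\operatorname{Re}\gamma_n>0$; the other case follows by reflection. Write $\int_0^z\gamma_n=t(z)+i\beta(z)$. In the variable $t$, the operator $\mathcal V_n$ is a convolution up to unimodular factors:
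$$\mathcal V_nf(z)=\frac{e^{-i\beta(z)}}{2\pi}\int\frac{e^{i\xi t(z)}}{1+i\xi}\,\tilde f(\xi)\,d\xi,\qquad \tilde f(\xi)=\int e^{-i\xi t+i\beta}f\,dz .$$
Put $r=N/\alpha_n$. We have $|\tilde f|\le C$, and $\int|\tilde f|^2\le Cr$ by Plancherel's theorem. With $\omega(\xi)=(1+|\xi|)^{-1}+r^{-1}$, splitting the integrals at $|\xi|=r$ gives
$$\int\omega|\tilde f|^2\,d\xi\le C\log(2+r),\qquad\int\frac{d\xi}{\omega\,(1+\xi^2)}\le C\log(2+r).$$
The $n$th piece therefore costs at most $C\log(2+N/\alpha_n)$. The sum of these costs over $N/2\le|n|\le2N$ is at most $CN$. ∎

For a trace class operator $K$, both $|\det(I-K)|$ and the norm of the adjugate $\det(I-K)(I-K)^{-1}$ are at most $\exp\|K\|_{\rm tr}$. The determinant and the adjugate are entire functions of $K$ [GK].

The family $K(s)=K(G(s),AN)$ is weakly holomorphic and locally bounded in trace norm. Hence
$$d(s)=\det(I-K(s))$$
and the adjugate of $I-K(s)$ are holomorphic on $D_N$. Both are bounded by $e^{CVN}$.

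### 4.3 A lower bound at zero frequency

**Proposition 4.3.** *If $N\ge8$ is a power of two, then $|d(0)|\ge e^{-CVN}/C'$.*

*Proof.* For $n\ge1$, let $G^{(n)}$ be the right inverse of $-\Delta$ whose kernel on the $k$th mode is $e^{-|k||z-z'|}/2|k|$ if $|k|\ge n$, and is the Volterra kernel from $+\infty$ if $|k|<n$. Then $G(0)=G^{(N)}$. Put
$$d_n(M)=\det\bigl(I-K(G^{(n)},M)\bigr).$$
We must bound $d_N(AN)$ from below. Directly from the kernels,
$$G^{(n+1)}f=G^{(n)}f-l_1(f)e_1-l_2(f)e_2,\tag{4.5}$$
where
$$(e_1,e_2)=e^{-nz}(\cos ny,\sin ny),\qquad (l_1,l_2)(f)=\frac1{2\pi n}\int e^{nz}(\cos ny,\sin ny)f\,dx .$$
By (4.5) and Proposition 4.2, all the operators $K$ below are of trace class. Note also that $\Gamma_M\sigma=O(e^{-M|z|})$ at infinity for $\sigma\in X$.

*Step 1: $|d_1(8A)|\ge1/C'$.* Let $M=8A$ and $K=K(G^{(1)},M)$. Then $\|K\|_{\rm tr}\le C'$. If $I-K$ is invertible, then $d_1(M)^{-1}=\det(I+K(I-K)^{-1})$. By the Fredholm alternative, it therefore suffices to prove that $\|\sigma\|_X\le C'\|f\|_X$ whenever $f=(I-K)\sigma$.

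Let $v=S(G^{(1)},M)\sigma$. Then $P_0v=f$ and $v=(-\Delta+M^2)G^{(1)}\Gamma_M\sigma$. All these functions grow at most linearly, so
$$K\sigma=M^2\,\nabla\eta\cdot J_M\nabla v .$$
Fix a smooth $\chi(z)$ equal to $z$ for $z\le-2h$ and to $0$ for $z\ge-h$. Write
$$v=\Gamma_Mf+a\chi+v_0,\qquad a=\frac1{2\pi}\int f .$$
By conservation of flux, $a$ is the slope of $v$ at $-\infty$. Hence $v_0$ is bounded and its gradient decays exponentially. It satisfies
$$P_0v_0=f_0:=M^2\eta\Gamma_Mf+a\chi''.$$
Here $\int f_0=0$, and $\|e^{|z|}f_0\|_2\le C'\|f\|_1$ by Lemma 4.1. The energy identity and the Poincaré inequality $\inf_{c_1}\|e^{-|z|}(v_0-c_1)\|_2\le C\|\nabla v_0\|_2$ give $\|\nabla v_0\|_2\le C'\|f\|_1$.

The kernel of $J_M$ lies in $L^1\cap L^2$. The kernel of $\nabla J_M\Gamma_M$ is bounded, by the estimate for the short part in Proposition 4.2. Thus $\|J_M\nabla v\|_\infty\le C'\|f\|_1$. Since $\sigma=f+K\sigma$, the required bound follows.

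*Step 2: $|d_1(2M)|\ge e^{-CVM}|d_1(M)|$ for $M=2^jA$, $j\ge3$.* Write $G=G^{(1)}$ and $J=J_{2M}$. On functions decaying like $e^{-2|z|}$ we have $G=J+4M^2GJ$. Therefore
$$(I+4M^2G)(I-3M^2J)=I+M^2G .$$
By (4.3), $\Gamma_{2M}(I-K(J,M))=(I-3M^2J)\Gamma_M$. Combining these identities gives
$$S(G,M)=S(G,2M)\bigl(I-K(J,M)\bigr).$$
Apply $P_0$ and take determinants to obtain $d_1(M)=d_1(2M)\det(I-K(J,M))$. By Proposition 4.2, the last factor has modulus at most $e^{CVM}$.

Steps 1 and 2 give $|d_1(AN)|\ge e^{-CVN}/C'$.

*Step 3: $|d_{n+1}(M)|\ge e^{-CV}|d_n(M)|$ for $M=AN$ and $1\le n<N$.* By induction, $d_n(M)\ne0$. For $j=1,2$ put
$$\sigma_j=\bigl(I-K(G^{(n)},M)\bigr)^{-1}(\nabla\eta\cdot\nabla e_j),\qquad v_j=e_j+S(G^{(n)},M)\sigma_j .$$
These functions are real, and $P_0v_j=0$ by (4.3). The rank two formula (4.5) gives
$$d_{n+1}(M)=d_n(M)\det\Theta,\qquad\Theta_{ij}=\delta_{ij}+l_i(M^2\Gamma_M\sigma_j).$$
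The matrix $\Theta$ compares the two ends of the cylinder:
$$v_j=e_j+o(e^{-nz})\quad(z\to-\infty),\qquad v_j=\sum_i\Theta_{ij}e_i+o(e^{-nz})\quad(z\to+\infty).$$

Pass to the conformal coordinate $\zeta=e^{-z+iy}$. For a unit vector $\mathbf c\in\mathbb R^2$, the solution $v=\sum c_jv_j$ is harmonic near $\infty$ and near $0$. Its leading terms there are $\operatorname{Re}(a_\infty\zeta^n)$ and $\operatorname{Re}(a_0\zeta^n)$, where $|a_\infty|=1$ and $|a_0|=|\Theta\mathbf c|$.

The function $F=\sqrt\eta\,\partial_\zeta v$ satisfies
$$\partial_{\bar\zeta}F=-\frac{\partial_\zeta\eta}{2\eta}\,\bar F .$$
Let $\omega$ be the solid Cauchy transform of $\partial_{\bar\zeta}F/F$, this quotient being taken as $0$ where $F=0$. Then $e^{-\omega}F$ is entire, $\omega(\infty)=0$, and
$$|\omega(0)|\le\frac1{4\pi}\int_{\mathbb C}\frac{|\nabla_\zeta\eta|}{\eta\,|\zeta|}\,dA=\frac1{4\pi}\int_{\mathcal C}\frac{|\nabla\eta|}{\eta}\,dx\le CV .$$
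The entire function $e^{-\omega}F$ is asymptotic to $\frac n2a_\infty\zeta^{n-1}$ at infinity and is $O(|\zeta|^{n-1})$ at zero. It therefore equals $\frac n2a_\infty\zeta^{n-1}$, so $a_0=e^{\omega(0)}a_\infty$. Both singular values of $\Theta$ are consequently at least $e^{-CV}$.

Multiplying over $1\le n<N$ completes the proof. ∎

### 4.4 Proof of Theorem 3.1

First let $\eta$ be smooth, as above. Write $p=p_n(s,b)$, so that $P_sp=-\nabla\eta\cdot\nabla p$. Using the adjugate, define
$$\sigma=d(s)(I-K(s))^{-1}(\nabla\eta\cdot\nabla p),\qquad u_n(s,b)=d(s)p+S(G(s),AN)\sigma .$$
This is holomorphic in $s$ and linear in $b$. By (4.3) it solves $P_su=0$.

On $|z|\le3h$ we have $|p|+|\nabla p|\le CNe^{ChN}|b|$ and $|\varphi|\le ChN$. Proposition 4.2 bounds $\|e^\varphi\sigma\|_1$. Lemma 4.1 and the boundedness of $e^\varphi G(s)e^{-\varphi}$ then give
$$\|e^\varphi(u_n-d\,p_n)\|_{L^2(\mathcal C)}\le C'e^{C(h+V)N}|b| .\tag{4.6}$$
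Powers of $N$ have been absorbed into $C'e^{hN}$. Caccioppoli's inequality and Proposition 4.3 now give (a).

For general $\eta$, apply this construction to mollifications $\eta_\epsilon$, keeping $N$ fixed. The resulting holomorphic families are bounded in $H^1$ of every bounded set, uniformly in $\epsilon$. By Montel's theorem there is a subsequence along which $d$ converges locally uniformly and $u_n(s,b)$ converges weakly in $H^1_{\rm loc}$ for all $s$ and $b$. The limits are holomorphic. They solve $P_su=0$, because $\eta_\epsilon\to\eta$ boundedly and almost everywhere. The bounds (a) and (4.6) persist. Interior estimates in $z>h$ turn (4.6) into (b).

To prove (c), let
$$v=d(0)w-\sum_{|n|<N}u_n(0,b_n(w)).$$
The function $w-\sum_{|n|<N}p_n(0,b_n(w))$ is $O(e^{-Nz})$ as $z\to+\infty$ and $O(e^{(N-1)|z|})$ as $z\to-\infty$. Together with (4.6), this gives $e^{(N-1/2)z}v\in L^2(\mathcal C)$. Since $v$ is harmonic near both ends, it extends to a solution on the whole $\zeta$-plane, with $v=O(|\zeta|^N)$ at zero and $v=O(|\zeta|^{N-1})$ at infinity.

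We may take $v$ real. By the Stoilow factorization [AIM], $v=\operatorname{Re}(H\circ\Phi)$, where $H$ is entire and $\Phi$ is a quasiconformal homeomorphism of $\mathbb C$ fixing $0$. Moreover $\Phi$ is conformal near $0$ and $\infty$, where $\eta=1$. So $\operatorname{Re}H$ satisfies the same two bounds as $v$. The bound at infinity makes $H$ a polynomial of degree less than $N$. The bound at zero then forces $\operatorname{Re}H=0$. ∎

### 4.5 Confined waves: proof of Theorem 3.2

We use the following case of the two constants theorem. There is an absolute $\theta>0$ such that, for $E$ holomorphic on the unit disc,
$$|E|\le1\ \text{ on the disc},\quad|E|\le\epsilon\ \text{ on }[\tfrac12,1)\quad\Longrightarrow\quad|E(0)|\le\epsilon^\theta .\tag{4.7}$$

Let $L$ now act on all of $\mathcal C$. Let $\mathcal H$ be the closed space of those $v\in L^2$ for which $\cos(t\sqrt L)v$ is supported in $Q$ for $|t|\le T$. If $u$ is as in the theorem, its even and odd parts in time show that $u(0)$ and $u_t(0)$ belong to $\mathcal H$. It therefore suffices to prove that $\mathcal H=\{0\}$. Let $v\in\mathcal H$.

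*Step 1: $v$ is orthogonal to every static solution.* For $\mu\ge1$, the function
$$f=(L+\mu^2)^{-1}v=\mu^{-1}\int_0^\infty e^{-\mu t}\cos(t\sqrt L)v\,dt$$
has $L^2$ norm $O(e^{-\mu T})$ outside $Q$. Choose $\chi\in C_c^\infty(-h,2h)$ equal to $1$ near $[0,h]$. If $P_{\mu^2}u=0$, then
$$\int\rho\eta\,vu=-\int f\,(2\chi'u_z+\chi''u).$$

Apply this to the holomorphic function $E(s)=\int\rho\eta\,v\,u_n(s,b)$. By Theorem 3.1(a), it is bounded on $D_N$ by $C'e^{C(h+V)N}|b|$. On the outer half of the positive radius it satisfies the same bound multiplied by $e^{-cTN}$. Thus (4.7) gives
$$|E(0)|\le C'e^{C(h+V)N-cTN}|b| .$$
For a static solution $w$ and large $N$, Theorem 3.1(a) and (c) now yield
$$\Bigl|\int\rho\eta\,vw\Bigr|\le C'N^2e^{C(h+V)N-cTN}.$$
If $C_0$ is large enough, the right side tends to zero as $N\to\infty$.

*Step 2: $v=Lf$ for some $f\in\mathcal H$.* Since $\int\rho\eta v=0$, the Lax–Milgram theorem gives a solution of $P_0f=\rho\eta v$ with $\nabla f\in L^2$. It is harmonic outside $Q$ and has a limit at each end. Normalize it to tend to $0$ at $+\infty$.

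Let $w_0$ be $z$ or one of the functions $e^{\pm|k|z+iky}$, $k\ne0$. The same theorem gives a static solution $w$ with $\nabla(w-w_0)\in L^2$. Apply Green's identity to $f$ and $w$ on a long cylinder, and use Step 1. The choice $w_0=z$ shows that $f$ tends to $0$ at $-\infty$. The other choices show that all nonzero Fourier modes of $f$ vanish at both ends. Hence $f$ is supported in $Q$. Finally,
$$\cos(t\sqrt L)f=f-\int_0^t(t-t')\cos(t'\sqrt L)v\,dt',$$
so $f\in\mathcal H$.

*Step 3: conclusion.* By Step 2, the inverse of the Dirichlet operator on $Q$ leaves $\mathcal H$ invariant. This inverse is compact, injective and self-adjoint. If $\mathcal H\neq\{0\}$, it therefore has an eigenvector in $\mathcal H$. By Step 2 again, this gives a nonzero solution of $Lf=\lambda f$ on all of $\mathcal C$, with $\lambda$ real, that is supported in $Q$.

But a solution of a planar divergence form elliptic equation with real bounded measurable coefficients vanishes identically if it vanishes on an open set [Al]. Hence $\mathcal H=\{0\}$. ∎

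### 4.6 Bounded domains: proof of Theorem 3.3

A dilation of space and time multiplies $T$, $V$ and $\operatorname{diam}\Omega$ by the same factor. We may therefore assume that $\operatorname{diam}\Omega=1$ and $\Omega\subset(0,1)^2\subset\mathcal C$. The first medium then extends to an element of $\mathcal F(1,V)$. Let $\tau$ be the time supplied by Theorem 3.2, and suppose that $T\ge4\tau$. We work with real functions.

*The vectors $W_1(t)g$ with $0\le t\le\tau$ span a dense subspace of $L^2(\Omega)$.* Suppose that $v$ is orthogonal to them. Then the Neumann wave $L_1^{-1/2}\sin(t\sqrt{L_1})v$ has zero trace for $|t|\le\tau$. Its extension by zero solves (2.1) on $\mathcal C$ during that time. Theorem 3.2 gives $v=0$.

*The data agree for all time.* The product formula for sines gives
$$\bigl(W_j(t)g,\,W_j(t')g'\bigr)_{L^2(\rho_j\eta_j)}=\tfrac12\bigl\langle g',\,(R_j(t+t')-R_j(t-t'))g\bigr\rangle .\tag{4.8}$$
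Hence there is an isometry $U:L^2(\rho_1\eta_1)\to L^2(\rho_2\eta_2)$ with $UW_1(t)=W_2(t)$ for $|t|\le2\tau$. We also have the recurrence
$$W_j(t+\tau)+W_j(t-\tau)=2\cos\bigl(\tau\sqrt{L_j}\bigr)W_j(t).$$
Taking $0\le t\le\tau$ and using density, we obtain $U\cos(\tau\sqrt{L_1})=\cos(\tau\sqrt{L_2})U$. The recurrence then gives $UW_1(t)=W_2(t)$ for all $t$. By (4.8) with $t'=t$, we conclude that $R_1=R_2$ for all time.

*The coefficients agree.* The Dirichlet-to-Neumann maps $\mathcal D_j(\mu)=\mathcal N_j(\mu)^{-1}$ agree for $\mu>0$, and by continuity also for $\mu=0$. We now use the theorem of Astala and Päivärinta [AP]:

> On a bounded simply connected planar domain, two measurable conductivities bounded above and away from zero coincide if their Dirichlet-to-Neumann maps coincide.

It gives $\eta_1=\eta_2=:\eta$.

Let $\psi_j$ solve $\operatorname{div}\eta\nabla\psi_j=\rho_j\eta\psi_j$ with boundary value $1$. Then $\psi_j\le1$. Comparison with a positive solution on a larger disc, together with Harnack's inequality, shows that $\psi_j$ is bounded away from zero.

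Let $u$ solve the same equation with Lipschitz boundary value $f$. For every Lipschitz function $\chi$,
$$\int_\Omega\eta\psi_j^2\,\nabla(u/\psi_j)\cdot\nabla\chi=\int_\Omega\eta(\psi_j\nabla u-u\nabla\psi_j)\cdot\nabla\chi=\langle\mathcal D_j(1)f,\chi\rangle-\langle\mathcal D_j(1)1,f\chi\rangle .$$
Thus the conductivities $\eta\psi_1^2$ and $\eta\psi_2^2$ have the same Dirichlet-to-Neumann map. By [AP] again, $\psi_1=\psi_2$. Their equations now give $\rho_1=\rho_2$. ∎

### 4.7 Reflection data: proof of Theorem 3.4

Let $u_j$ be a solution in the $j$th medium, and let $g_j=-\eta_j\partial_zu_j|_{z=0}\in H^{-1/2}(\mathbb T)$ be its flux. Define the bilinear pairing
$$[u_1,u_2]=\langle g_1,u_2\rangle-\langle g_2,u_1\rangle .$$
If $s=\mu^2>0$ and both solutions lie in $H^1(\mathcal C_+)$, the symmetry of $\mathcal N_1$ gives
$$[u_1,u_2]=\bigl\langle g_1,(\mathcal N_2(\mu)-\mathcal N_1(\mu))g_2\bigr\rangle.\tag{4.9}$$
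Decay below the slab involves the square roots $\sqrt{n^2+s}$, which may branch inside $D_N$. We first uniformize them.

*Step 1: a common parameter.* Fix $n,n'$ with $a=|n|$ and $a'=|n'|$ in $[1,N)$. Put $\xi_0=a+a'$ and
$$\lambda=\frac12\Bigl(\xi+\frac{a^2-a'^2}{\xi}\Bigr),\qquad\lambda'=\xi-\lambda,$$
$$s=\lambda^2-a^2=\lambda'^2-a'^2=\frac{(\xi^2-\xi_0^2)\bigl(\xi^2-(a-a')^2\bigr)}{4\xi^2}.$$
Let $r=N/(300\Lambda)$, and define
$$\mathcal O=\begin{cases}\{|\xi-\xi_0|<r\}&\text{if }\xi_0\ge2r,\\[2pt] \{\xi_0^2/(8r)<|\xi|<8r\}&\text{if }\xi_0<2r.\end{cases}$$
On $\mathcal O$ we have $|s|\le7rN$ in the first case and $|s|\le68r^2$ in the second. Hence $s\in D_N$ and $|\lambda|,|\lambda'|\le2N$.

At $\xi_0$ we have $(s,\lambda,\lambda')=(0,a,a')$. For real $\xi>\xi_0$ we have $s=\mu^2>0$, both $\lambda$ and $\lambda'$ are positive, and $\mu\ge(\xi-\xi_0)/2$.

*Step 2: propagation of smallness.* Take the families of Theorem 3.1 for the two media, and set
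$$E(\xi)=\bigl[\,u^{(1)}_n(s,(1,-\lambda)),\ u^{(2)}_{n'}(s,(1,-\lambda'))\,\bigr].$$
This function is holomorphic on $\mathcal O$ and bounded by $B=C'e^{C(h+V)N}$. For real $\xi\ge\xi_0+r/2$ in $\mathcal O$, both solutions lie in $H^1(\mathcal C_+)$ by Theorem 3.1(b). For large $N$, (2.2) and (4.9) therefore give $|E|\le\epsilon B$ at these points, with $\epsilon=C'e^{-rT/4}$.

We claim that $|E(\xi_0)|\le\epsilon^{\theta'}B$ for an absolute $\theta'>0$. When $\mathcal O$ is a disc, this is (4.7). Otherwise, apply the two constants theorem in the annulus $2r<|\xi|<8r$, slit along $[3r,4r]$. It gives $|E|\le\epsilon^{2\theta'}B$ on the circle $|\xi|=4r$. Since $\xi_0$ is the geometric mean of $\xi_0^2/(4r)$ and $4r$, Hadamard's three circles theorem proves the claim. Thus
$$|E(\xi_0)|\le C'e^{C(h+V)N-cTN},$$
uniformly in $n$ and $n'$.

Let $w_j$ be a static solution in the $j$th medium that tends to $0$ as $z\to+\infty$. Then $b_0(w_j)=0$, and for $n\neq0$ the vector $b_n(w_j)$ is a bounded multiple of $(1,-|n|)$. Theorem 3.1(a) and (c) give
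$$|[w_1,w_2]|\le C'N^2e^{C(h+V)N-cTN}.$$
If $C_0$ is large enough, letting $N\to\infty$ gives $[w_1,w_2]=0$.

*Step 3: density.* The coordinate $\zeta$ maps $\mathcal C_+$ onto the punctured unit disc. Let $\mathcal D_j$ be the static Dirichlet-to-Neumann map of $\eta_j$ on the disc. The operator $\mathcal D_j+|D_y|$ is an isomorphism from $H^{1/2}/\mathbb C$ onto the mean zero elements of $H^{-1/2}$. Consequently the solutions $f$ of
$$(\mathcal D_j+|D_y|)f=2|k|e^{iky},\qquad k\ne0,$$
span a dense subspace of $H^{1/2}/\mathbb C$.

Each such $f$ is the trace of a static solution. For $z>0$ take the finite energy solution with trace $f$, and for $z<0$ take
$$e^{z|D_y|}f-2\sinh(|k|z)e^{iky}.$$
The fluxes match at $z=0$ by the choice of $f$. After subtraction of a constant, the solution tends to $0$ at $+\infty$.

Step 2 now shows that the bilinear forms of $\mathcal D_1$ and $\mathcal D_2$ agree on a product of dense subspaces. Hence $\mathcal D_1=\mathcal D_2$, and [AP] gives $\eta_1=\eta_2$. ∎

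## 5 Conclusions

### 5.1 Discontinuities without geometry

The proofs never locate an interface or cross one. The irregularity of the impedance enters only through its total variation, and does so twice. It is the mass of the measure in the trace norm estimate of Proposition 4.2. It also bounds the loss in transmitting one Fourier mode through the slab in Proposition 4.3.

In the plane there are about $2N$ lateral modes below frequency $N$. Both bounds are therefore exponential in $N$, which is the rate that a finite recording time can offset.

### 5.2 What remains open

The results have three limitations.

- The recording time is not shown to be optimal. We do not prove that shorter records determine the shallow part of the medium.
- The speed of the reference medium must be layered. Theorem 3.4 does not assert that reflection data determine that speed.
- At least one of the two impedances in Theorem 3.3 must have bounded variation. We do not settle whether time-limited data distinguish all bounded measurable planar media.
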